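\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\La}{\Lambda}
\begin{document}

\title[On factors of Gibbs measures for the Ising model]{On factors of Gibbs measures for the Ising model at and below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an invariant Gibbs measure for the Ising model on $\Z^d$, $d\geq 2$, at inverse temperature $\beta$, and let $\pi_b$ be decimation, the factor map that keeps the spins on $b\Z^d$. We show that for every $b\geq2$ there is $\beta_b$, strictly larger than the critical value $\beta_c$, such that $\pi_b\mu$ is a Gibbs measure for an exponentially decaying potential whenever $\beta<\beta_b$. The renormalization map on potentials is holomorphic on a Banach space neighborhood of the critical point. We then determine the behavior for large $b$ on the whole phase diagram: $\pi_b\mu$ is Gibbsian for all large $b$ off the coexistence line, and non-Gibbsian for all large $b$ on it. For $b=2$ and zero field we find the exact threshold. In the plane, $\pi_2\mu$ is Gibbsian if and only if $\cosh 2\beta\leq 1+\sqrt2$. Finally, the zero-field model remains Gibbsian for all times under independent spin flips if and only if $\beta\leq\beta_c$.
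\end{abstract}
\maketitle

\section{Introduction}

Let $\pi:X\to Y$ be a one-block factor map between full shifts over $\Z^d$ and let $\mu$ be a Gibbs measure for a potential $\varphi$ on $X$. Is $\pi\mu$ a Gibbs measure for a potential $g$ on $Y$? If so, how regular is $g$, and how does it depend on $\varphi$?

For $d=1$ and regular $\varphi$, the image is a Gibbs measure by results of Chazottes and Ugalde \cite{CU}, Pollicott and Kempton \cite{PK} and Piraino \cite{Pir}; see \cite{BP} for a survey. Yayama \cite{Y} showed that, for subshifts with specification, the image is always a Gibbs measure for a sequence of functions. She asked when the sequence can be replaced by one continuous function, and pointed to renormalization group transformations as a place where such questions arise.

For $d\geq2$ these questions concern the foundations of the renormalization group. That theory explains critical behavior by assuming that the map $\varphi\mapsto g$ exists and is smooth near a critical potential, although the free energy is singular there. The basic example is the Ising model under the decimation $(\pi_b\sigma)_x=\sigma_{bx}$, which becomes a one-block factor map when the sites are grouped into cubes of side $b$. Griffiths and Pearce \cite{GP} and Israel \cite{Is} justified the assumption in strong fields and at high temperature, and argued that it can fail elsewhere. Van Enter, Fern\'andez and Sokal \cite{EFS} proved that $\pi_b\mu$ is not Gibbsian in zero field at sufficiently low temperature. Martinelli and Olivieri \cite{MO1} showed that, at low temperature in a nonzero field, a large enough $b$ restores the Gibbs property.

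Much less is known near the critical point. Haller and Kennedy \cite{HK} proved that the renormalized potential exists there in two planar examples, and Yin \cite{Yin} studied derivatives of the map under their hypothesis. One of the examples is decimation with $d=b=2$, for $\beta$ up to about $1.36\beta_c$. For the same transformation, the negative result of \cite{EFS} starts at about $1.73\beta_c$. To our knowledge, existence of the map at the critical point was open for $d\geq3$, and loss of the Gibbs property was not known for $\beta$ arbitrarily close to $\beta_c$. In this paper we settle both problems for decimation.

In Section \ref{sec3} we ask whether the renormalization map exists at the critical point. Theorem \ref{main1} shows that it does for all $d\geq 2$ and $b\geq2$, and that it is holomorphic on an open set of potentials. This set contains the Ising potentials with any field and with $\beta<\beta_b$, where $\beta_b>\beta_c$. The main tool is a correlation inequality of Ding, Song and Sun \cite{DSS}, who used it to prove strong spatial mixing for $\beta<\beta_c$. We use it to compare the system in each fiber of $\pi_b$ with the zero-field model on $\Z^d\setminus b\Z^d$, which is still subcritical at $\beta_c$.

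In Section \ref{sec4} we relate the Gibbs property of the image to phase transitions in the fibers. Proposition \ref{visible} shows that a phase transition over a nonconstant periodic point always destroys the Gibbs property. Its proof needs no low temperature estimate. As a consequence, Theorem \ref{btwo} gives the exact threshold for $b=2$ in zero field, closing the gap between \cite{HK} and \cite{EFS}.

In Section \ref{sec5} we treat all $\beta>\beta_c$. Theorem \ref{main2} shows that, for large $b$, the Gibbs property fails exactly on the coexistence line. The same method applies to the evolution of the Ising model under independent spin flips. In zero field, van Enter, Fern\'andez, den Hollander and Redig \cite{EFHR} showed that the Gibbs property is kept at sufficiently high initial temperature and is eventually lost at sufficiently low initial temperature. Theorem \ref{noise} shows that the dividing value is the critical temperature.

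\section{Background}

Throughout, $d\geq 2$, $\Omega=\{-1,1\}^{\Z^d}$ and $\La_n=[-n,n]^d\cap\Z^d$. The shifts are $(\theta_x\sigma)_y=\sigma_{x+y}$, and $\sigma^x$ is $\sigma$ with the spin at $x$ flipped. For a function $\varphi$ on $\Omega$, let $V_n(\varphi)$ be the supremum of $|\varphi(\sigma)-\varphi(\sigma')|$ over pairs that agree on $\La_n$. We call $\varphi$ \emph{H\"older} if $V_n(\varphi)$ decays exponentially. In that case, for $\sigma,\sigma'$ differing at finitely many sites, put
$$H(\sigma,\sigma')=\sum_{y\in\Z^d}\big(\varphi(\theta_y\sigma')-\varphi(\theta_y\sigma)\big),\qquad D_x\varphi(\sigma)=H(\sigma,\sigma^x).$$

\begin{definition}\label{defgibbs}
A probability measure $\mu$ on $\Omega$ is a \emph{Gibbs measure for} a real H\"older function $\varphi$ if
$$\int F(\sigma^x)\,d\mu(\sigma)=\int Fe^{D_x\varphi}\,d\mu\quad\text{for all }x\in\Z^d,\ F\in C(\Omega).$$
An invariant probability measure $\nu$ is \emph{Gibbsian} if there is a continuous function $r>0$ with $\int F(\eta^0)\,d\nu(\eta)=\int Fr\,d\nu$ for all $F\in C(\Omega)$.
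\end{definition}

The first condition is equivalent to the usual DLR equations. The second says that $\nu$ has positive continuous conditional probabilities, which is the notion of \cite{EFS}. It holds whenever $\nu$ is a Gibbs measure for an absolutely summable interaction.

For a finite set $A$ and a possibly complex $\varphi$, define
$$Z_A(\sigma)=\sum_{\sigma'}e^{H(\sigma,\sigma')},\qquad E_AF(\sigma)=\frac1{Z_A(\sigma)}\sum_{\sigma'}e^{H(\sigma,\sigma')}F(\sigma'),$$
where $\sigma'$ runs over the configurations equal to $\sigma$ off $A$. We use $E_A$ only when $Z_A$ has no zeros. Then $E_AF$ does not depend on the spins in $A$, and $E_AE_B=E_A$ for $B\subset A$. For real $\varphi$, $E_A$ is the conditional expectation given the spins off $A$, under every Gibbs measure for $\varphi$.

Next we define the spaces of potentials. Fix $\alpha>0$ and $x\in\Z^d$. Consider decompositions $F=\sum_XF_X$, where $X$ runs over the finite connected sets containing $x$ and $F_X$ is a complex function of the spins in $X$. The \emph{weight} of the decomposition is $\sum_Xe^{\alpha(|X|-1)}\|F_X\|_\infty$, and $\|F\|_{\alpha,x}$ is the infimum of the weights. Different $x$ give equivalent norms. The functions of finite norm form a Banach space $\B_\alpha$, which we equip with $\|\cdot\|_{\alpha}=\|\cdot\|_{\alpha,0}$. We need three elementary facts.
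\begin{itemize}
\item[(B1)] Each norm $\|\cdot\|_{\alpha,x}$ is submultiplicative, and $V_n(F)\leq2e^{-\alpha n}\|F\|_\alpha$.
\item[(B2)] Closed balls of $\B_\alpha$ are closed under pointwise limits.
\item[(B3)] The map $D_x:\B_\alpha\to\B_{\alpha/2}$ is linear and bounded.
\end{itemize}
Fact (B1) follows from the definition. For (B2), pass to a subsequence along which every $F_X$ converges, and note that the terms with large $|X|$ have uniformly small sum. For (B3), note that exactly $|X|$ translates of $X$ contain $x$.

The Ising potential with $\beta>0$ and $h\in\R$ is
$$\varphi_{\beta,h}(\sigma)=\beta\sum_{i=1}^d\sigma_0\sigma_{\mathbf e_i}+h\sigma_0 .$$
It has more than one Gibbs measure exactly on the \emph{coexistence line} $h=0$, $\beta>\beta_c$. We write $\langle\cdot\rangle^\pm_\La$ for expectation in $\La$ with $\pm$ boundary condition. We freely use the FKG and Griffiths inequalities, monotonicity in the boundary condition, and monotone couplings of stochastically ordered measures (see \cite{FV}). We also use the following three theorems.

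\begin{theorem}\cite{DSS}\label{dss}
On a finite graph with couplings $J_{uv}\geq0$, let $\langle\cdot\rangle_k$ denote expectation with respect to the weights $\exp(\sum J_{uv}\sigma_u\sigma_v+\sum k_u\sigma_u)$. For every real field $k$, every field $k'\geq0$ and every vertex $y$,
$$\langle\sigma_y\rangle_{k+k'}-\langle\sigma_y\rangle_{k-k'}\leq2\langle\sigma_y\rangle_{k'}.$$
\end{theorem}

\begin{theorem}\label{mix}
For the Ising model on $\Z^d$, the difference $\langle\sigma_0\rangle^+_{\La_n}-\langle\sigma_0\rangle^-_{\La_n}$ decays exponentially in $n$ if $h=0$ and $\beta<\beta_c$ \cite{ABF,DRT}, and also if $h\neq0$ \cite{Ott}. It tends to $0$ if $h=0$ and $\beta=\beta_c$ (see \cite{ADS} and the references there).
\end{theorem}

Given the spins of a zero-field Ising model, open each edge joining equal spins independently with probability $1-e^{-2\beta}$. This is the Edwards--Sokal coupling. The open edges follow the random-cluster measure, and given them, the clusters not attached to the boundary carry independent uniform signs. Call a translate of $\La_k$ \emph{good} if the open edges inside it form a cluster meeting all $2d$ faces, and all its other clusters have $\ell^\infty$-diameter less than $k$. Otherwise call it \emph{bad}.

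\begin{theorem}\cite{Pis,Bo}\label{coarse}
Let $\beta>\beta_c$. There are numbers $\epsilon_k\to0$ such that $\La_k$ is bad with probability at most $\epsilon_k$ under the random-cluster measure on $\La_{2k}$ with any boundary condition.
\end{theorem}

For this formulation see \cite{DGR}. For $d=2$ it follows from duality and the exponential decay in \cite{DRT}.

We study two kinds of images $\nu$ of an Ising Gibbs measure $\mu$.
\begin{itemize}
\item[(D)] \emph{Decimation.} Here $\nu=\pi_b\mu$ with $b\geq2$. The spins $\eta_x=\sigma_{bx}$ are \emph{visible}, and the spins on $G=\Z^d\setminus b\Z^d$ are \emph{hidden}.
\item[(N)] \emph{Noise.} Given $\sigma$, choose the $\eta_x$ independently with probabilities $e^{p\eta_x\sigma_x}/(2\cosh p)$, where $0<p<\infty$, and let $\nu$ be the law of $\eta$. The spins $\eta_x$ are visible, and the spins $\sigma_x$ on $G=\Z^d$ are hidden. We regard $\eta_x$ as located at $x$.
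\end{itemize}
In case (N), $\nu$ is the result of flipping all spins independently at rate one for a time $t$, where $e^{-2t}=\tanh p$.

In both cases the joint system is an Ising ferromagnet, the graph $G$ is connected, and no two visible spins interact. Flipping $\eta_x$ multiplies the weight of a configuration by
\begin{equation}\label{w}
w_x=e^{-2\eta_x\ell_x},\qquad \ell_x=h+\beta\sum_{y\sim bx}\sigma_y\ \text{ in (D)},\qquad \ell_x=p\sigma_x\ \text{ in (N)}.
\end{equation}

\section{Factors of Gibbs measures near the critical point}\label{sec3}

In this section we construct the renormalization map. For $y\in G$, consider the zero-field model on $G\cap(y+\La_n)$ in which the visible spins in $y+\La_n$ are deleted and all spins outside $y+\La_n$ equal $+1$. Let $m_n=m_n(\beta)$ be the maximum over $y\in G$ of the mean of $\sigma_y$ in this model. It is nondecreasing in $\beta$. In case (D), define
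$$\beta_b=\sup\{\beta: m_n(\beta)\text{ decays exponentially in }n\}.$$

\begin{theorem}\label{main1}
Let $d\geq2$ and $b\geq2$. Then $\beta_b>\beta_c$. For all $0<\beta<\beta_b$, $h\in\R$ and $a>0$, there are $\alpha>0$, an open ball $U\subset\B_a$ centered at $\varphi_{\beta,h}$, and a bounded holomorphic map
$$\RG:U\to\B_\alpha$$
with the following property. If $\varphi\in U$ is real, then $\RG\varphi$ is real, and $\pi_b$ sends every Gibbs measure for $\varphi$ to a Gibbs measure for $\RG\varphi$.
\end{theorem}

Taking $(\beta,h)=(\beta_c,0)$ gives the following.

\begin{coro}
In every dimension $d\geq2$, every decimation of the critical Ising measure is a Gibbs measure for a H\"older potential. The renormalized potential is a real analytic function of $(\beta,h)$ on a neighborhood of $(\beta_c,0)$, and hence across an initial segment of the coexistence line.
\end{coro}

\begin{remark}
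The plan of showing that the hidden spins are uniformly in a high temperature phase is that of \cite{HK}. The passage from mixing in all subvolumes to analyticity goes back to Dobrushin and Shlosman \cite{DS}. Our fibers are not translation invariant, so we prove what we need directly, by an induction on the volume in the spirit of \cite{Do}.
\end{remark}

We begin with an estimate valid in both cases (D) and (N). For $A\subset G$, define
$$I_n(A)=\sup\tfrac12\big(\langle\sigma_y\rangle^+-\langle\sigma_y\rangle^-\big).$$
Here $y\in A$, the spins in $A\cap(y+\La_n)$ are free, and all spins outside $y+\La_n$ equal $+1$ or $-1$ as indicated. The remaining spins in $y+\La_n$ are frozen, with the same values in both terms. The supremum is over $y$ and the frozen values. A superscript $0$ on $E_A$, and on objects derived from it, will refer to the Ising model.

\begin{lemma}\label{infl}
Let $A\subset G$ and $h\in\R$.
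\begin{itemize}
\item[(i)] $I_n(A)\leq m_n$.
\item[(ii)] Let $x\in\Z^d$ and $B=A\cap(x+\La_{n+1})$, and let $F$ depend on the spins in $x+\La_1$. If two configurations agree on $x+\La_{n+1}$, then the values of $E^0_BF$ at them differ by at most $4\cdot3^d\|F\|_\infty I_n(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply Theorem \ref{dss} on the graph $A\cap(y+\La_n)$. Let $k$ be $h$ plus the field of the frozen spins in $y+\La_n$, and let $k'_u$ be $\beta$ times the number of neighbors of $u$ outside $y+\La_n$. By the Griffiths inequality, $\langle\sigma_y\rangle_{k'}$ does not decrease when $A$ is enlarged to $G$. So it is at most $m_n$.

(ii) Both measures on $\{-1,1\}^B$ lie between the two obtained by setting all spins outside $x+\La_{n+1}$ to $-1$ and to $+1$. Couple each of them monotonically with the latter. For $y\in B\cap(x+\La_1)$ we have $y+\La_n\subset x+\La_{n+1}$, so the coupled spins at $y$ differ with probability at most $I_n(A)$. Now sum over $y$.
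\end{proof}

For the rest of this section we are in case (D).

\begin{proposition}\label{strict}
$\beta_b>\beta_c$.
\end{proposition}

The proof is given at the end of the section. For finite $A\subset G$ and $x\in\Z^d\setminus A$, put
$$R_{A,x}=E_A\big(e^{D_x\varphi}\big).$$
Suppose that $y\in G\setminus A$ and that $Z_A$ and $1+R_{A,y}$ have no zeros. Splitting the sums according to the spin at $y$ gives
\begin{equation}\label{step}
Z_{A\cup\{y\}}=Z_A(1+R_{A,y}),\qquad E_{A\cup\{y\}}=K_{A,y}E_A,
\end{equation}
where
$$K_{A,y}F(\sigma)=F(\sigma)+\frac{R_{A,y}(\sigma)}{1+R_{A,y}(\sigma)}\big(F(\sigma^y)-F(\sigma)\big).$$

Fix $\beta<\beta_b$, $h$ and $a$. Let $\kappa=e^{4d\beta+2|h|}$, so that $\kappa^{-1}\leq R^0_{A,x}\leq\kappa$. For $L\geq1$ put
$$N=|\La_{L+1}|,\qquad \epsilon=\frac1{20N},\qquad\alpha=\frac\epsilon N,\qquad\delta=4\cdot3^d\kappa\, m_{L-1}.$$
Since $m_n$ decays exponentially, we can fix $L$ so that $N\geq\max\{\kappa,2/a\}$ and $e\delta\leq\epsilon/2$.

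Given $A$ and $x$, let $B=A\cap(x+\La_L)$. Let $S_{A,x}$ be the function obtained from $R^0_{B,x}$ by setting all spins outside $x+\La_L$ to $+1$. It depends only on the spins in $(x+\La_L)\setminus A$ and takes values in $[\kappa^{-1},\kappa]$. By Lemma \ref{infl},
\begin{equation}\label{close}
\|R^0_{B,x}-S_{A,x}\|_\infty\leq\delta .
\end{equation}

\begin{proposition}\label{uniform}
There is an open ball $U\subset\B_a$ centered at $\varphi_{\beta,h}$ such that, for all $\varphi\in U$, all finite $A\subset G$ and all $x\notin A$, the function $Z_A$ has no zeros and
$$\|R_{A,x}-S_{A,x}\|_{\alpha,x}\leq\epsilon .$$
\end{proposition}

\begin{proof}
Let $B\subset x+\La_L$ with $x\notin B$. By (B1) and (B3), both $Z_B$ and the numerator of $R_{B,x}$ are continuous functions of $\varphi\in\B_a$ with values in the Banach algebra $\B_{a/2}$. The function $Z_B^0$ is positive and depends on finitely many spins, so it is invertible in this algebra. Up to translation there are finitely many pairs $(B,x)$. Hence we can choose $U$ so that, for all these pairs and all $\varphi\in U$, $Z_B$ has no zeros and
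\begin{equation}\label{ball}
e\,\|R_{B,x}-R^0_{B,x}\|_{a/2,x}\leq\epsilon/2 .
\end{equation}
Fix $\varphi\in U$ and $A$, and assume that the conclusion holds for all proper subsets of $A$.

Let $A'\subset A$ and $y\in A\setminus A'$, and write $R=R_{A',y}$ and $S=S_{A',y}$. We have $\|(1+S)^{-1}\|_{\alpha,y}\leq e^{\alpha N}\leq2$ and $\|R-S\|_{\alpha,y}\leq\epsilon\leq1/4$. So $1+R$ is invertible, with $\|(1+R)^{-1}\|_{\alpha,y}\leq4$. Taking $A'=A\setminus\{y\}$ in (\ref{step}), we see that $Z_A$ has no zeros. Moreover
$$\frac R{1+R}=s+\zeta,\qquad s=\frac S{1+S}\in(0,1),\qquad\zeta=\frac{R-S}{(1+R)(1+S)},\qquad\|\zeta\|_{\alpha,y}\leq8\epsilon .$$

Suppose that $F$ depends on the spins in a finite connected set $X\ni y$, and write $F^y(\sigma)=F(\sigma^y)$. Choose a decomposition $\zeta=\sum_{Y\ni y}\zeta_Y$ of weight at most $17\epsilon/2$. Then
$$K_{A',y}F=\big((1-s)F+sF^y\big)+\sum_Y\zeta_Y\,(F^y-F).$$
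The first term depends on the spins in $X\cup(y+\La_L)$ and has supremum norm at most $\|F\|_\infty$. The term indexed by $Y$ depends on the spins in $X\cup Y$ and has supremum norm at most $2\|\zeta_Y\|_\infty\|F\|_\infty$. Thus $K_{A',y}$ replaces a term attached to $X$ by terms attached to connected supersets of $X$, and it multiplies the weight by at most
$$e^{\alpha N}+17\epsilon\leq e^{18\epsilon}.$$

Now let $F$ depend on the spins in a finite connected set $X\ni x$. Write $X\cap A=\{y_1,\dots,y_j\}$ and $A_i=A\setminus\{y_1,\dots,y_i\}$. Since $E_{A_j}F=F$, (\ref{step}) gives
$$E_AF=K_{A_1,y_1}\cdots K_{A_j,y_j}F .$$
Every set produced along the way contains $X$, and hence all the $y_i$. So the preceding estimate applies $j\leq|X|$ times, and
\begin{equation}\label{key}
\|E_AF\|_{\alpha,x}\leq e^{(\alpha+18\epsilon)|X|}\|F\|_\infty\leq e^{|X|/N}\|F\|_\infty .
\end{equation}
This includes the case $A=\emptyset$, which starts the induction. Since $1/N\leq a/2$, summing over a decomposition gives
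\begin{equation}\label{key2}
\|E_AF\|_{\alpha,x}\leq e\,\|F\|_{a/2,x}\quad\text{for all }F\in\B_{a/2}.
\end{equation}

Finally, let $x\notin A$ and $B=A\cap(x+\La_L)$. We have $R_{A,x}=E_AR_{B,x}$ and $E_AS_{A,x}=S_{A,x}$. Therefore
$$R_{A,x}-S_{A,x}=E_A\big(R^0_{B,x}-S_{A,x}\big)+E_A\big(R_{B,x}-R^0_{B,x}\big).$$
By (\ref{close}), and (\ref{key}) with $X=x+\La_{L+1}$, the first term has norm at most $e\delta\leq\epsilon/2$. By (\ref{ball}) and (\ref{key2}), the second has norm at most $\epsilon/2$.
\end{proof}

The next lemma is the standard telescoping argument of Sullivan \cite{Su}. Let $\eta^{<}$ agree with $\eta$ at the sites that precede $0$ in the lexicographic order, and equal $+1$ elsewhere.

\begin{lemma}\label{pot}
Let $u$ be a real H\"older function. Let $\nu$ be a probability measure with $\int F(\eta^x)\,d\nu=\int Fe^{u\circ\theta_x}\,d\nu$ for all $x$ and $F$. Then $\nu$ is a Gibbs measure for the H\"older function
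$$g(\eta)=1_{\{\eta_0=-1\}}\,u(\eta^{<}).$$
The map $u\mapsto g$ is linear and does not increase $\|\cdot\|_\alpha$.
\end{lemma}

\begin{proof}
The hypothesis implies that $\nu$ has full support. Pass from $\eta$ to $\eta'$ by finitely many flips, adding the value of $u\circ\theta_x$ at the current configuration for each flip at $x$. The sum $c(\eta,\eta')$ is the logarithm of a Radon--Nikodym derivative. So it is independent of the sequence of flips almost everywhere, and by continuity everywhere.

Suppose that $\eta$ has finitely many minus spins. Creating them in lexicographic order gives $c(+,\eta)=\sum_xg(\theta_x\eta)$. Hence $D_xg(\eta)=c(\eta,\eta^x)=u(\theta_x\eta)$. Such $\eta$ are dense, so $D_xg=u\circ\theta_x$. The last assertion follows by applying the formula for $g$ to each term of a decomposition.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main1}}\\
The first assertion is Proposition \ref{strict}. Take $U$ from Proposition \ref{uniform}. For $n\geq L$ let $r_n=R_{G\cap\La_n,0}$. The function $S=S_{G\cap\La_n,0}$ depends neither on $n$ nor on $\varphi$, and $\|r_n-S\|_\alpha\leq\epsilon$.

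If $\varphi$ is real and $n'>n$, then $r_{n'}=E_{G\cap\La_{n'}}r_n$ is an average of $r_n$ over hidden spins. Since $r_n$ does not depend on the hidden spins in $\La_n$, we get $\|r_{n'}-r_n\|_\infty\leq V_n(r_n)$. By (B1), $r_n$ converges uniformly.

Now let $\varphi=\varphi_1+i\varphi_2\in U$ with $\varphi_1,\varphi_2$ real. The set of complex $z$ with $\varphi_1+z\varphi_2\in U$ is open and convex, and contains $0$ and $i$. For fixed $\sigma$, the values $r_n(\sigma)$ are uniformly bounded holomorphic functions of $z$, and they converge for real $z$. By Vitali's theorem they converge at $z=i$.

Thus $r_n$ has a pointwise limit $r$ for every $\varphi\in U$, and $r(\sigma)$ is holomorphic in $\varphi$. By (B2), $\|r-S\|_\alpha\leq\epsilon$. So $\|r/S-1\|_\alpha\leq2\kappa\epsilon\leq1/10$, and the power series for the logarithm defines
$$v=\log S+\log(r/S)\in\B_\alpha .$$
The map $\varphi\mapsto v$ is bounded, and $v(\sigma)$ is holomorphic in $\varphi$ for each $\sigma$. On a complex line, the Taylor coefficients of $v$ are pointwise Cauchy integrals. By (B2) and the convexity of balls, they satisfy the Cauchy estimates in $\|\cdot\|_\alpha$. Hence $\varphi\mapsto v$ is holomorphic into $\B_\alpha$.

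The function $v$ is continuous and is unchanged by flipping finitely many hidden spins. So $v=u\circ\pi_b$ for some $u$. If $X\ni0$ is connected, then $\{\lfloor y/b\rfloor:y\in X\}$ is connected, has at most $|X|$ elements, and contains every $x$ with $bx\in X$. Setting the hidden spins to $+1$ in a decomposition of $v$ therefore gives $\|u\|_\alpha\leq\|v\|_\alpha$. Define $\RG\varphi$ to be the function $g$ of Lemma \ref{pot}. Then $\RG$ is bounded and holomorphic, and it is real on real potentials.

Let $\varphi\in U$ be real, let $\mu$ be a Gibbs measure for $\varphi$, and let $\nu=\pi_b\mu$. For $F\in C(\Omega)$,
\begin{equation}\label{image}
\int F(\eta^0)\,d\nu=\int(F\circ\pi_b)\,e^{D_0\varphi}\,d\mu=\int(F\circ\pi_b)\,r_n\,d\mu\longrightarrow\int Fe^u\,d\nu .
\end{equation}
Applying this to the translates of $\mu$ by $b\Z^d$ gives the hypothesis of Lemma \ref{pot}. So $\nu$ is a Gibbs measure for $\RG\varphi$.\qed\\

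It remains to prove Proposition \ref{strict}. We follow the method of Aizenman and Grimmett \cite{AG}, which compares derivatives with respect to different couplings.\\

\noindent\textbf{Proof of Proposition \ref{strict}}\\
Fix $o\in G$ and $\La=o+\La_n$ with $n\geq b$. Consider the zero-field Ising model on all of $\La$, with plus boundary condition and couplings $J_{uv}\in[\beta_c/2,2\beta_c]$. Let $M$ be the mean of $\sigma_o$. Call an edge \emph{inner} if both ends are in $\La$. Call it \emph{special} if it is inner and has an end in $b\Z^d$. We claim that
\begin{equation}\label{diffineq}
\sum_{uv\text{ inner}}\frac{\partial M}{\partial J_{uv}}\leq C\sum_{uv\text{ special}}\frac{\partial M}{\partial J_{uv}}
\end{equation}
for a constant $C=C(d,b)\geq1$.

Take two independent copies $\sigma,\sigma'$ and put $\tau_x=\sigma_x\sigma'_x$. Given $\tau$, the configuration $\sigma$ is an Ising model with coupling $2J_{uv}$ if $\tau_u=\tau_v$, and $0$ otherwise. Add its Edwards--Sokal edges. That is, open $uv$ with probability $1-e^{-4J_{uv}}$ if $(\sigma_u,\sigma'_u)=(\sigma_v,\sigma'_v)$, and keep it closed otherwise. Write $\leftrightarrow$ for connection by open edges, and let
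$$\mathcal E(u,v)=\{\tau_o=-1,\ o\leftrightarrow u,\ v\leftrightarrow\La^c\}.$$
The function $\tau$ is constant on clusters and equals $1$ off $\La$. Averaging over the signs of the clusters, we obtain
\begin{align*}
\frac{\partial M}{\partial J_{uv}}&=\tfrac12\EE\big[(\sigma_o-\sigma_o')(\sigma_u\sigma_v-\sigma'_u\sigma'_v)\big]\\
&=2\EE\big[\sigma_o\sigma_u\sigma_v1_{\{\tau_o=-1,\ \tau_u\neq\tau_v\}}\big]=2\PP(\mathcal E(u,v))+2\PP(\mathcal E(v,u)).
\end{align*}

An inner edge $uv$ lies in a cube $Q\subset\La$ with $b$ sites on each side. This cube is a $2$-connected graph and contains a special edge $u'v'$. On $\mathcal E(u,v)$, choose open paths from $o$ to $u$ and from $\La^c$ to $v$, and stop them at their first vertices $y_1,y_2$ in $Q$. The two paths carry different values of $\tau$, so $y_1\neq y_2$. By Menger's theorem, $Q$ contains two vertex-disjoint paths from $\{y_1,y_2\}$ to $\{u',v'\}$.

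Modify the configuration as follows. Close every edge meeting $Q$, except for the last edges of the stopped paths. Give each vertex of the new path from $y_i$ the value $(\sigma_{y_i},\sigma'_{y_i})$, and open the edges of the two new paths. The result is an allowed configuration in $\mathcal E(u',v')\cup\mathcal E(v',u')$. Only the spins in $Q$ and the edges meeting $Q$ have changed. So the modification is boundedly many to one and changes probabilities by a bounded factor. The same applies to $\mathcal E(v,u)$. Hence $\partial M/\partial J_{uv}\leq C'\partial M/\partial J_{u'v'}$ with $C'=C'(d,b)$. Each special edge is used boundedly often, and (\ref{diffineq}) follows.

Let $t_0=\beta_c/(4C)$ and $\beta_c\leq\beta<\beta_c+t_0$, and put $\beta_0=\beta-t_0<\beta_c$. For $0\leq t\leq t_0$, give the special edges coupling $\beta_0-Ct$, the other inner edges coupling $\beta_0+t$, and the boundary edges coupling $\beta$. All these values lie in $[\beta_c/2,2\beta_c]$. By (\ref{diffineq}), $M$ is nonincreasing in $t$.

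At $t=t_0$, deleting the visible spins in $\La$ can only decrease $M$, and it gives the model that defines $m_n(\beta)$. At $t=0$, $M$ is at most $\langle\sigma_0\rangle^+_{\La_{n-1}}$ for the zero-field model at $\beta_0$. By Theorem \ref{mix}, $m_n(\beta)$ decays exponentially. Thus $\beta_b\geq\beta_c+t_0$.\qed

\section{Gibbsian images and phase transitions in the fibers}\label{sec4}

In this section $\mu$ is an invariant Gibbs measure for $\varphi_{\beta,h}$, and $\nu$ is its image in case (D) or (N). Freezing the visible spins at $\eta$ leaves a ferromagnet on $G$ in a field that depends on $\eta$. Let $\G(\eta)$ be its set of Gibbs measures. We prove one sufficient and one necessary condition for $\nu$ to be Gibbsian. For $b=2$ and $h=0$ the two conditions coincide, which gives the following theorem.

\begin{theorem}\label{btwo}
Let $h=0$. Then $\pi_2\mu$ is Gibbsian if and only if the zero-field Ising model on $\Z^d\setminus2\Z^d$ has a unique Gibbs measure at $\beta$. For $d=2$ this holds if and only if $\cosh2\beta\leq1+\sqrt2$.
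\end{theorem}

For $d=2$ the ``only if'' part is due to \cite{Is,EFS}. The sufficient condition below is a form of a well-known principle (see \cite{EFS,HK}).

\begin{lemma}\label{suff}
If $I_n(G)\to0$, then $\nu$ is Gibbsian. If $I_n(G)$ decays exponentially, then $\nu$ is a Gibbs measure for a H\"older function.
\end{lemma}

\begin{proof}
Let $r_n=E^0_{G\cap\La_n}w_0$, with $w_0$ as in (\ref{w}). By Lemma \ref{infl}(ii), $V_n(r_n)\leq CI_{n-1}(G)$. As in the proof of Theorem \ref{main1}, $\|r_{n'}-r_n\|_\infty\leq V_n(r_n)$ for $n'>n$. So $r_n$ converges uniformly to a positive function $r$ of the visible spins, and $V_n(r)\leq3CI_{n-1}(G)$. The computation (\ref{image}) shows that $r$ satisfies Definition \ref{defgibbs}. For the second assertion, apply Lemma \ref{pot} to $\log r$.
\end{proof}

In the other direction, the arguments of \cite{EFS} show that distant visible spins can select a phase in $\G(\eta)$. We replace that step by a comparison of the free energies of sparse defects.

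\begin{proposition}\label{visible}
Suppose that $\nu$ is Gibbsian. Then $\G(\eta^*)$ is a singleton for every nonconstant $\eta^*\in\Omega$ with a finite orbit.
\end{proposition}

\begin{proof}
Let $r$ be as in Definition \ref{defgibbs} and put $c_y=r(\theta_y\eta^*)$. Let $\rho^+$ and $\rho^-$ be the largest and smallest elements of $\G(\eta^*)$. They inherit the periodicity of $\eta^*$. We evaluate each $w_y$ at $\eta^*$, so that it is a function of the hidden spins. Choose $x,x'$ with $\eta^*_x=-1$ and $\eta^*_{x'}=1$. Then $w_x$ is increasing and $w_{x'}$ is decreasing. In case (N), read $b=1$ below.

Let $k$ be large and such that $\eta^*$ is $k\Z^d$-periodic. Put $P=\{4kj:j\in\La_n\}$ and $\Delta=\La_{4kn+2k}$. Write $[\eta]$ for the cylinder defined by $\eta$ on $\Delta$. For nonempty $T\subset\{x,x'\}$, let
$$W_T=\sum_\eta\frac{\nu[\eta]}{\nu[\eta^*]},$$
where $\eta$ runs over the configurations obtained from $\eta^*$ by flipping exactly one spin of $z+T$ for each $z\in P$. We estimate $W_T$ in two ways.

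First, perform the flips one at a time. A flip at $y$ multiplies the measure of the current cylinder by the average of $r\circ\theta_y$ over that cylinder. All points of that cylinder agree with $\eta^*$ on $y+\La_k$. Hence
\begin{equation}\label{first}
\Big|\frac{\log W_T}{|P|}-\log\sum_{y\in T}c_y\Big|\leq V_k(\log r).
\end{equation}

Second, use the DLR equations in the box $\La_{b(4kn+2k)}$, whose visible spins are those indexed by $\Delta$. For fixed $k$, a change of boundary condition multiplies each weight by $e^{O(n^{d-1})}$. Since visible spins do not interact,
\begin{equation}\label{second}
W_T=e^{O(n^{d-1})}\Big\langle\prod_{z\in P}\sum_{y\in T}w_{z+y}\Big\rangle .
\end{equation}
Here the expectation is over the hidden spins in the box, the visible spins in the box are frozen at $\eta^*$, and we may choose the boundary condition.

For $T=\{x\}$, choose the plus boundary condition. By the FKG inequality and monotonicity, the expectation in (\ref{second}) is at least $\rho^+(w_x)^{|P|}$. For $T=\{x'\}$, the minus boundary condition gives in the same way at least $\rho^-(w_{x'})^{|P|}$. Compare with (\ref{first}), and let $n\to\infty$ and then $k\to\infty$. We obtain
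\begin{equation}\label{lower}
\rho^+(w_x)\leq c_x,\qquad\rho^-(w_{x'})\leq c_{x'}.
\end{equation}

For $T=\{x,x'\}$, condition on the spins outside the boxes $bz+\La_{bk}$, $z\in P$. The factors in (\ref{second}) become independent. So the expectation is at most $\gamma_k^{|P|}$, where $\gamma_k$ is the largest mean of $w_x+w_{x'}$ in $G\cap\La_{bk}$ over all hidden boundary conditions, with visible spins $\eta^*$. By (\ref{first}), $\liminf_k\gamma_k\geq c_x+c_{x'}$. A limit point $\rho$ of the maximizing measures lies in $\G(\eta^*)$, and by (\ref{lower}),
$$\rho(w_x)+\rho(w_{x'})\geq\rho^+(w_x)+\rho^-(w_{x'}).$$
Since $\rho^-\leq\rho\leq\rho^+$, it follows that $\rho(w_x)=\rho^+(w_x)$ and $\rho(w_{x'})=\rho^-(w_{x'})$.

Couple $\rho$ and $\rho^+$ monotonically. As $w_x$ is strictly increasing in some hidden spin, the two configurations agree almost surely at that spin. Suppose that they agree almost surely at some $y\in G$. The conditional mean of $\sigma_y$ is strictly increasing in each neighboring hidden spin, and it has the same expectation under both measures. So the configurations also agree almost surely at the neighbors of $y$. Since $G$ is connected, $\rho=\rho^+$. In the same way $\rho=\rho^-$.
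\end{proof}

From now on $\eta^*_x=(-1)^{x_1+\dots+x_d}$ is the alternating configuration used in \cite{Is,EFS}.\\

\noindent\textbf{Proof of Theorem \ref{btwo}}\\
For $b=2$, each hidden spin has either no visible neighbor, or two with opposite values in $\eta^*$. So $\G(\eta^*)$ is the set of zero-field Gibbs measures on $G$. If it is not a singleton, then $\pi_2\mu$ is not Gibbsian by Proposition \ref{visible}.

If it is a singleton, then the plus state on $G$ has zero magnetization. Fixing the outermost layer of hidden spins at $+1$ in the definition of $m_n$, we see that $m_n\to0$. Lemmas \ref{infl}(i) and \ref{suff} show that $\pi_2\mu$ is Gibbsian.

For $d=2$, $G$ is a square lattice with an extra vertex on each edge. Summing out these vertices gives the square lattice model at $\beta'$, where $e^{2\beta'}=\cosh2\beta$. That model has a unique Gibbs measure exactly when $e^{2\beta'}\leq1+\sqrt2$.\qed

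\section{Images of Gibbs measures below the critical temperature}\label{sec5}

In this section we show that the coexistence line is exactly the set where repeated decimation does not produce Gibbs measures. We keep the notation of Section \ref{sec4}.

\begin{theorem}\label{main2}
Let $d\geq2$ and let $\mu$ be an invariant Gibbs measure for $\varphi_{\beta,h}$.
\begin{itemize}
\item[(i)] If $\beta\leq\beta_c$, then $\pi_b\mu$ is a Gibbs measure for a H\"older function for every $b\geq2$.
\item[(ii)] If $h\neq0$, then the same holds for all sufficiently large $b$.
\item[(iii)] If $\beta>\beta_c$ and $h=0$, then for all sufficiently large $b$ the measure $\pi_b\mu$ is not Gibbsian.
\end{itemize}
In particular, $\beta_b\to\beta_c$ as $b\to\infty$.
\end{theorem}

\begin{theorem}\label{noise}
Let $\nu$ be the image of $\mu$ in case (N). If $\beta\leq\beta_c$, then $\nu$ is Gibbsian for all $h$ and $p$. If $\beta>\beta_c$ and $h=0$, then for all sufficiently small $p>0$ it is not Gibbsian.
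\end{theorem}

The negative statements come from the next proposition. Its proof uses the fact that $\eta^*$ is symmetric under reflection in lattice hyperplanes.

\begin{proposition}\label{hidden}
Let $\beta>\beta_c$ and $h=0$. Then $\G(\eta^*)$ is not a singleton in case (D) for all large $b$, and in case (N) for all small $p$.
\end{proposition}

\begin{proof}
In case (D) let $k=b$. In case (N) let $k$ be a large odd integer and suppose that $p\leq k^{-d}$. Take the Edwards--Sokal coupling for the zero-field Ising model on the torus of side $8kj$. In case (D), condition it on the visible spins being $\eta^*$. In case (N), multiply it by $\exp(p\sum_x\eta^*_x\sigma_x)$ and normalize. Call the result $\PP_j$.

The density of $\PP_j$ with respect to the original coupling is at most $K^{(8j)^d}$, where $K=\max\{1+e^{4d\beta},e^2\}$. Indeed, in case (D) each of the $(8j)^d$ visible spins takes the prescribed value with conditional probability at least $1/K$. In case (N) the exponent is at most $(8j)^d$ in absolute value. Note that $K$ does not depend on $k$.

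The measure $\PP_j$ is invariant under reflection in each hyperplane $\{x_i=c\}$ with $c\in k\Z$. Given the spins and edges in the fixed set of the reflection, the two halves of the torus are independent and have mirror-image laws. So $\PP_j$ is reflection positive for these reflections.

Say that $x$ is bad if the box $kx+\La_k$ is bad. This event is invariant under the reflections of the box. The boxes with $x$ in a fixed class modulo $2\Z^d$ tile the torus, and there are $(4j)^d$ of them. For a subset $Y$ of one class, the chessboard estimate (\cite{FILS}; see also \cite[Chapter 10]{FV}) states that
$$\PP_j(\text{all }x\in Y\text{ are bad})\leq\PP_j(\text{all }x\text{ in the class are bad})^{|Y|/(4j)^d}.$$
The class contains $j^d$ points $x$ whose boxes $kx+\La_{2k}$ are disjoint. By Theorem \ref{coarse} and the domain Markov property of the random-cluster measure, the probability on the right is at most $K^{(8j)^d}\epsilon_k^{j^d}$.

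Put $\delta_k=K\epsilon_k^{1/8^d}$, which tends to $0$. Every finite set has at least a fraction $2^{-d}$ of its points in one class. So, for large $k$, a limit point $\PP$ of the measures $\PP_j$ satisfies
\begin{equation}\label{peierls}
\PP(\text{all }x\in Y\text{ are bad})\leq\delta_k^{|Y|}\quad\text{for all finite }Y\subset\Z^d.
\end{equation}
Under $\PP$ the law $\rho$ of the hidden spins lies in $\G(\eta^*)$, and given the spins, the edges are opened independently as before.

Let $s_x=0$ if $x$ is bad. Otherwise let $s_x$ be the spin of the cluster that meets all faces of $kx+\La_k$. If $x$ and $y$ are good nearest neighbors, this cluster contains a path of diameter at least $k$ in the intersection of the two boxes. That path belongs to the large cluster of $ky+\La_k$, so $s_x=s_y$.

We now use the Peierls argument in the plane spanned by $\mathbf e_1,\mathbf e_2$. Join bad sites at $\ell^\infty$-distance one into components. By (\ref{peierls}), all components are finite when $8\delta_k<1$. Suppose that a component of diameter $l-1$ contains or surrounds a given site. Then it includes a self-avoiding path of $l$ sites starting within distance $l$ of that site. So the probability that some component contains or surrounds $0$ or $n\mathbf e_1$ is at most
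$$2\sum_{l\geq1}(2l+1)^2(8\delta_k)^l,$$
which is at most $1/4$ for large $k$. Outside this event we can join $0$ to $n\mathbf e_1$ by a nearest neighbor path of good sites, going around each component along its outer boundary. Hence
\begin{equation}\label{lro}
\EE[s_0s_{n\mathbf e_1}]\geq1/2\quad\text{for all }n.
\end{equation}

Translation by $k\mathbf e_1$ followed by a global spin flip preserves $\PP$. So $\EE[s_{n\mathbf e_1}]=(-1)^n\EE[s_0]$. Suppose that $\G(\eta^*)=\{\rho\}$. Then $\rho$ is tail trivial. For $n\geq3$, the variables $s_0$ and $s_{n\mathbf e_1}$ are conditionally independent given the spins, and their conditional means depend only on the spins in their boxes. Hence their covariance tends to $0$. Along odd $n$ this gives $\EE[s_0s_{n\mathbf e_1}]\to-\EE[s_0]^2\leq0$, contradicting (\ref{lro}).
\end{proof}

For $h\neq0$ we combine Ott's estimate in Theorem \ref{mix} with a finite size argument for monotone systems, of the kind used in \cite{MO2}.

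\begin{lemma}\label{field}
Let $h\neq0$. In case (D), $I_n(G)$ decays exponentially if $b$ is large.
\end{lemma}

\begin{proof}
Let $b>4L$, with $L$ to be chosen. For $y\in G$, let $Q=y+\La_{2L}$ if $y+\La_L$ contains a visible site $z$, and $Q=y+\La_L$ otherwise. In the first case $z$ is the only visible site in $Q$, and $z+\La_L\subset Q$.

Consider the Ising model on $Q$ with no frozen spins. By Theorem \ref{mix} and a monotone coupling, the laws of $(\sigma_y,\sigma_z)$ under any two boundary conditions are within $Ce^{-cL}$ in total variation. In the second case the same holds for the law of $\sigma_y$. Each value of $\sigma_z$ has probability at least $(1+e^{4d\beta+2|h|})^{-1}$. So, after freezing $\sigma_z$ if it is present, the boundary condition on $Q$ changes the mean of $\sigma_y$ by at most $C'e^{-cL}$. The constants do not depend on $L$ or $b$.

Now let $n>2L+1$, and couple monotonically the two measures on $G\cap(y+\La_n)$ in the definition of $I_n(G)$. They disagree at a given hidden neighbor of $Q$ with probability at most $I_{n-2L-1}(G)$. If they agree at all such sites, the conditional means of $\sigma_y$ given the spins outside $Q$ are equal. Therefore
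$$I_n(G)\leq C'e^{-cL}\,|\La_{2L+1}|\,I_{n-2L-1}(G).$$
Choose $L$ so that the coefficient is at most $1/2$, and iterate.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main2}}\\
Part (i) follows from Theorem \ref{main1} and (B1). Part (ii) follows from Lemmas \ref{field} and \ref{suff}, and part (iii) from Propositions \ref{hidden} and \ref{visible}. Given $\beta>\beta_c$, part (iii) and Theorem \ref{main1} give $\beta_c<\beta_b\leq\beta$ for all large $b$.\qed\\

\noindent\textbf{Proof of Theorem \ref{noise}}\\
In case (N), $m_n$ is the zero-field magnetization $\langle\sigma_0\rangle^+_{\La_n}$. By Theorem \ref{mix} it tends to $0$ for $\beta\leq\beta_c$, so Lemmas \ref{infl}(i) and \ref{suff} give the first assertion. The second follows from Propositions \ref{hidden} and \ref{visible}.\qed

\section{Question}

Our proofs use the fact that freezing the visible spins leaves a ferromagnet with pair interactions. This fails for the majority rule on cubes. Unlike decimation, that transformation is expected to have a nontrivial fixed point. Does Theorem \ref{main1} hold for the majority rule at $(\beta_c,0)$ when $d=2$ or $d=3$?

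\end{document}
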